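\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\H{{\mathcal H}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Stable Upper Ricci Bounds and Synthetic Einstein Spaces]
{Stable Upper Ricci Bounds and the Regularity of Synthetic Einstein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
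We define an upper Ricci bound for non-collapsed RCD$(K,n)$-spaces by averaging the rate at which the heat flow contracts the Wasserstein distance. We prove that this bound is stable under non-collapsed Gromov-Hausdorff convergence, and that it holds if and only if the space is a Riemannian manifold with the same Ricci bound outside a closed set of codimension at least three. In particular, a non-collapsed RCD$(K,n)$-space whose small balls have the model volume in the mean, up to a relative error $o(r^2)$, is a smooth Einstein manifold outside such a set. The main step is an $\epsilon$-regularity theorem which assumes no smoothness anywhere. Its proof uses a weak form of the Gauss-Bonnet formula on the two-dimensional fibres of harmonic maps.
\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

A synthetic theory of bounded Ricci curvature, and of Einstein spaces in particular, should have three properties. It should agree with the classical theory on manifolds. It should be closed under non-collapsed convergence, like the theory of lower bounds. And it should retain the regularity known for limits of Einstein manifolds from the work of Anderson \cite{An}, Cheeger-Colding \cite{CC} and Cheeger-Naber \cite{CN}. We give a definition and prove that it has all three.

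Sturm \cite{St} introduced several synthetic upper Ricci bounds. His strong and weak bounds reverse, for short times, the contraction estimate
$$W(\hat P_t\delta_x,\hat P_t\delta_y)\le e^{-Kt}d(x,y)$$
for the dual heat flow $\hat P_t$ in the $L^2$-Wasserstein distance $W$. By a theorem of Erbar and Sturm \cite{ES}, they fail on every non-Euclidean RCD cone. So they are not stable, since the Ricci flat Eguchi-Hanson spaces converge to $\R^4/\{\pm1\}$. The robust bound of \cite{St} passes to limits along which a certain modulus is uniform, and it excludes this example as well. The bound in terms of entropy is too generous: it regards every two-dimensional cone of angle less than $2\pi$ as Ricci flat, and therefore admits no $\epsilon$-regularity theorem. Another approach, through inequalities on path space, is due to Naber \cite{Na}.

We keep the heat flow, but integrate over the space before letting $t\to0$. Throughout, $n\ge3$ and $X=(X,d,m)$ is a \emph{non-collapsed} RCD$(K,n)$-space, that is, $m=\H^n$ \cite{DPG}. Put
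$$\vartheta_t(x):=\limsup_{y\to x}\frac1t\Big(1-\frac{W(\hat P_t\delta_x,\hat P_t\delta_y)}{d(x,y)}\Big).$$
This is a coarse Ricci curvature in the sense of Ollivier \cite{Ol}; see also \cite{GM}.

\begin{definition}\label{def}
A number $\kappa$ is an \emph{averaged upper Ricci bound} on an open set $U\subset X$ if
$$\limsup_{t\to0}\int\chi\,\vartheta_t\,dm\le\kappa\int\chi\,dm\qquad\text{for all }0\le\chi\in C_c(U).$$
We call $X$ a \emph{synthetic Einstein space} with constant $K$ if $K$ itself is such a bound on $X$.
\end{definition}

Our first main result is stability.

\begin{theorem}\label{thm-stab}
Let $(X_i,o_i)$ be non-collapsed RCD$(K,n)$-spaces with averaged upper Ricci bound $\kappa$ and $m(B_1(o_i))\ge v>0$. Then every pointed Gromov-Hausdorff limit has averaged upper Ricci bound $\kappa$. Thus this class of spaces is compact. In particular, so is the corresponding class of synthetic Einstein spaces.
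\end{theorem}

Our second main result identifies these spaces. A point is \emph{regular} if its tangent cones are Euclidean. An open set is \emph{Riemannian} if $d$ is locally induced there by a metric tensor $g$ which is of class $W^{2,p}_{loc}$ for all $p<\infty$. On such a set $\Ric$ is defined almost everywhere, and $\Ric\ge Kg$ by Bochner's inequality. A ball $B_r(x)$ is \emph{controlled} if it is Riemannian and carries harmonic coordinates in which $\frac12\le g\le2$ and $r|\partial g|+r^2|\Ric|\le1$. Let $r_H(x)$ be the supremum of all such $r\le1$.

\begin{theorem}\label{thm-struct}
The following are equivalent:
\begin{itemize}
\item[(i)] $\kappa$ is an averaged upper Ricci bound on $X$.
\item[(ii)] There is a closed set $S$ with $\H^{n-2}(S)=0$ such that $X\setminus S$ is Riemannian with $\Ric\le\kappa g$.
\end{itemize}
In this case $S$ can be taken to be the set of non-regular points, and then $\dim_\H S\le n-3$. Outside a set of dimension at most $n-4$, each point of $S$ has $\R^{n-3}\times(\R^3/\{\pm1\})$ as a tangent cone. Moreover, if $m(B_1(o))\ge v$ then
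\begin{equation}\label{rH}
\int_{B_1(o)}r_H^{-a}\,dm\le C(n,K,\kappa,v,a)\qquad\text{for all }0<a<3.
\end{equation}
\end{theorem}

The space $\R^{n-3}\times(\R^3/\{\pm1\})$ shows that the dimension bound and the range of $a$ are optimal.

Einstein spaces can also be recognized from volumes alone. Let $v_K(r)$ be the volume of an $r$-ball in the $n$-dimensional model space with $\Ric=Kg$, and put $Z_t(x)=(4\pi t)^{-n/2}\int e^{-d^2(x,\cdot)/4t}dm$. The mean volume deficit of small balls was introduced as a curvature by Kapovitch, Lytchak and Petrunin \cite{KLP}. Flaim, Hupp and Sturm \cite{FHS} call $X$ \emph{minimal} if
$$\liminf_{t\to0}\frac3t\int(1-Z_t)\,dm=nK\,m(X),$$
and show that a closed smooth manifold with $\Ric\ge Kg$ is minimal if and only if $\Ric=Kg$. We prove that smoothness need not be assumed.

\begin{theorem}\label{thm-einst}
The following are equivalent:
\begin{itemize}
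\item[(i)] $X$ is a synthetic Einstein space with constant $K$.
\item[(ii)] Outside a closed set of dimension at most $n-3$, $X$ is a smooth Riemannian manifold with $\Ric=Kg$.
\item[(iii)] For every ball $B\subset X$
$$\liminf_{r\to0}\frac1{r^2}\int_B\Big(1-\frac{m(B_r(x))}{v_K(r)}\Big)\,dm(x)=0.$$
\end{itemize}
For compact $X$, these conditions hold if and only if $X$ is minimal.
\end{theorem}

All three results rest on an $\epsilon$-regularity theorem. Put
$$D_r(x):=\Big|1-\frac{m(B_r(x))}{\omega_nr^n}\Big|+|K|r^2.$$
We say that $(V_\Lambda)$ holds on a nonempty open set $U$ if, along some sequence $r\to0$,
\begin{equation}\tag{$V_\Lambda$}
\limsup\frac1{r^2}\int\chi\,D_r\,dm\le\Lambda\int\chi\,dm\qquad\text{for all }0\le\chi\in C_c(U).
\end{equation}
This is a weak upper bound for the scalar curvature. Note that it implies $|K|\le\Lambda$.

\begin{theorem}\label{thm-eps}
There is $\epsilon=\epsilon(n)>0$ with the following property. Assume that $(V_\Lambda)$ holds on $B_r(o)\setminus S$, where $S$ is closed and $\H^{n-2}(S)=0$. If $\Lambda r^2\le\epsilon$ and $m(B_r(o))\ge(1-2\epsilon)\omega_nr^n$, then $B_{\epsilon r}(o)$ is controlled.
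\end{theorem}

For manifolds this is Anderson's theorem \cite{An}. The closest result for singular spaces is due to Antonelli and Sz\'ekelyhidi \cite{ASz}. They assume that $X$ is smooth with bounded Ricci curvature outside a closed set of Assouad codimension greater than two, and prove that the regular set is an open $C^{1,\alpha}$-Riemannian manifold. Theorem \ref{thm-struct} weakens their assumption to $\H^{n-2}(S)=0$. This is sharp, as products of $\R^{n-2}$ with cones show. More importantly, Theorem \ref{thm-eps} does not presuppose that any open part of $X$ is smooth. Under different hypotheses, regularity was obtained by Tian and Wang \cite{TW} for limits of smooth almost Einstein manifolds, and by Honda and Zhang \cite{HZ} for RCD-spaces with positive injectivity radius.

The difficulty is that $(V_\Lambda)$ concerns only the limit $r\to0$ and has exactly the scaling of a conical singularity of codimension two. We need a bound on the curvature at scale $1$ by the curvature at scale $s$, with no loss as $s\to0$ (Proposition \ref{prop-main}). If it failed, then on most scales the curvature would point in an almost constant direction. The Bianchi identity then forces it to look like the curvature of $\R^{n-2}$ times a surface. In that situation a Gauss-Bonnet formula shows that the curvature is still present at scale $s$.

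Several ideas are borrowed. We use the transformation theorem and the idea of the sharp splitting estimate from Cheeger-Jiang-Naber \cite{CJN}. The use of Gauss-Bonnet on level sets of harmonic functions is inspired by Stern \cite{Ste}. The blow-up of a divergence free matrix valued measure follows Ambrosio-Soner \cite{AS} and Lin \cite{Lin}. Section \ref{sec-codim} adapts the slicing argument of Cheeger-Naber \cite{CN}.

\bigskip

\noindent{\bf Some notations.}
We write $a\lesssim b$ for $a\le Cb$. Unless indicated otherwise, $c,C>0$ depend only on $n$ and on a lower bound for the volume ratios of the balls involved. For a ball $B$, the concentric ball with $\lambda$ times the radius is $\lambda B$, and $\|f\|_{p,B}=(\fint_B|f|^pdm)^{1/p}$. Matrices carry the Hilbert-Schmidt norm. The numbers $r_k=2^{-k}$, $k\in\mathbb Z$, are called dyadic.

\section{Heat Flow and Volume Growth}

We use the following standard facts about non-collapsed RCD$(K,n)$-spaces.
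\begin{itemize}
\item The ratio $m(B_r(x))/v_K(r)$ is nonincreasing and at most $1$. In particular, $D_r\lesssim D_R$ if $r\le R$ and $|K|R^2\le1$. Under a lower volume bound the class is compact and volume is continuous. Balls of almost maximal volume are almost Euclidean. Tangent cones are metric cones, and almost every point is regular. The points at which no tangent cone splits off $\R^{k+1}$ form a set of dimension at most $k$ \cite{DPG}.
\item The second order calculus and the measure valued Bochner inequality of \cite{Gi} are available. The tangent module has dimension $n$, and $\Delta=\tr\Hess$ \cite{Ha,DPG}. There are cut-off functions $\phi$ at every scale $r$ with $|K|r^2\le1$ such that $r|\nabla\phi|+r^2|\Delta\phi|\le C$.
\item The Poincar\'e and Sobolev inequalities hold, together with the usual bounds for Green functions \cite{BM}, the gradient estimate for the Poisson equation \cite{Ji}, and Gaussian bounds for the heat kernel $p_t$ and its gradient \cite{JLZ}. Harmonic functions and heat kernels are stable under convergence \cite{AH,AHT}.
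\end{itemize}
By elliptic regularity, controlled balls satisfy interior $W^{2,p}$-estimates. So a sequence of them subconverges, on smaller balls, in $C^{1,\alpha}$ and weakly in $W^{2,p}$, and bounds for $\Ric$ pass to the limit \cite{An}.

\subsection{From Transport Distances to Volumes}

\begin{proposition}\label{prop-vol}
If $\kappa$ is an averaged upper Ricci bound on $U$, then $(V_\Lambda)$ holds on $U$ with $\Lambda=C(n)(|K|+|\kappa|)$.
\end{proposition}

\begin{proof}
Let $|K|t\le1$. The local logarithmic Sobolev inequality for the heat flow implies Talagrand's inequality \cite{GL}
$$W^2(\hat P_t\delta_y,\hat P_t\delta_x)\le4t(1+C|K|t)\Ent(\hat P_t\delta_y\,|\,\hat P_t\delta_x).$$
By Rademacher's theorem \cite{Ch} and Fubini, for a.e.\ $x$ the functions $p_t(\cdot,z)$ are differentiable at $x$ for a.e.\ $z$, with respect to a chart whose blow-ups at $x$ are isometries onto $\R^n$. Let $y\to x$ with limiting unit direction $\xi$ in this chart. The function $a\log a-a+1$ is bounded by $(a-1)^2$ and asymptotic to $(a-1)^2/2$ at $a=1$. The Gaussian bounds therefore allow dominated convergence, and we get
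$$(1-t\vartheta_t(x))^2\le2t(1+C|K|t)\int\frac{(\partial_\xi p_t(x,z))^2}{p_t(x,z)}\,dm(z).$$
Put $I_t(x)=\int|\nabla_xp_t|^2/p_t\,dm(z)$. Summing over an orthonormal basis gives $\frac n{2t}-I_t\le n\vartheta_t+C|K|$.

Consider the pointed Nash entropy as a function of its base point, as in \cite{Ba}:
$$N_t(x)=\int p_t(x,z)\log p_t(x,z)\,dm(z)+\frac n2\log(4\pi et).$$
It satisfies $(\partial_t-\Delta)N_t=\frac n{2t}-I_t$ weakly. It is locally bounded, uniformly for small $t$. By convergence of heat kernels it tends to $0$ at regular points as $t\to0$. Hence, for $0\le\chi\in C_c(U)$ with bounded Laplacian,
\begin{equation}\label{nash}
\int\chi N_t\,dm\le t\,(n\kappa+C|K|)\int\chi\,dm+o(t).
\end{equation}
Laplace comparison gives $\int d^2(x,\cdot)\,d\hat P_t\delta_x\le2nt+C|K|t^2$. So Jensen's inequality yields
$$N_t\ge-\log Z_t-C|K|t\ge1-Z_t-C|K|t.$$
Finally, let $Z_t^K=1-nKt/3+O(K^2t^2)$ be the value of $Z_t$ in the model space. Then, by Bishop-Gromov,
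\begin{equation}\label{gauss}
\begin{split}
Z^K_t-Z_t(x)&=\int_0^\infty\big(v_K(r)-m(B_r(x))\big)\frac{r\,e^{-r^2/4t}}{2t(4\pi t)^{n/2}}\,dr\\
&\ge c(n)\Big(1-\frac{m(B_{\sqrt t}(x))}{v_K(\sqrt t)}\Big).
\end{split}
\end{equation}
Thus $D_{\sqrt t}\le C(N_t+C|K|t)$. The claim follows from \eqref{nash} and approximation of $\chi$ from above.
\end{proof}

\subsection{The Riemannian Part}

For smooth metrics the following is essentially contained in \cite[Section 3]{St}. We need it for metrics whose sectional curvature may be unbounded.

\begin{proposition}\label{prop-riem}
If $B_r(x)$ is controlled and $|K|r^2\le1$, then $\vartheta_t(x)\le C(n)r^{-2}$ for all $t$. If $U$ is Riemannian with locally bounded Ricci curvature, then for a.e.\ $x\in U$
$$\lim_{t\to0}\vartheta_t(x)=\max_{|\xi|=1}\Ric_x(\xi,\xi),\qquad
\lim_{r\to0}\frac1{r^2}\Big(1-\frac{m(B_r(x))}{v_K(r)}\Big)=\frac{\scal(x)-nK}{6(n+2)}.$$
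\end{proposition}

\begin{proof}
At a.e.\ point $g$ has a second order Taylor expansion. This reduces the last formula to the classical one. For the other assertions we work in harmonic coordinates. There harmonic functions, and $P_tf$ for bounded $f$, are of class $W^{3,p}_{loc}$.

{\bf (i) Upper estimate.} Let $|\xi|=1$, let $h$ be harmonic near $x$ with $h(x)=0$ and $\nabla h(x)=\xi$, and let $\phi$ be the product of $h$ with a smooth cut-off function. Integrate $\phi(z')-\phi(z)$ against an optimal coupling and apply Cauchy-Schwarz. If $y\to x$ with limiting direction $\xi$, this gives
$$\liminf\frac{W(\hat P_t\delta_x,\hat P_t\delta_y)}{d(x,y)}\ge\frac{\langle\nabla P_t\phi(x),\xi\rangle}{(P_t|\nabla\phi|^2(x))^{1/2}}.$$
Since $\Delta\phi$ vanishes near $x$, we have $\nabla P_t\phi(x)=\xi+O(t^2)$. By Bochner's formula,
$$P_t|\nabla\phi|^2(x)=1+2\int_0^tP_s\big[1_B\big(|\Hess h|^2+\Ric(\nabla h,\nabla h)\big)\big](x)\,ds+O(t^2)$$
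for a small ball $B$ about $x$.

On a controlled ball of radius $1$, take $h$ linear in the coordinates. We obtain $\vartheta_t(x)\le C$ for $t\le c$, and for larger $t$ we have $\vartheta_t\le1/t$. The first assertion follows by scaling.

At a Lebesgue point of $\Ric$, choose $h$ depending linearly on $\xi$ with $|\Hess h(x)|$ as small as we wish. Such functions exist by the Schauder estimates: on a tiny ball, solve the Dirichlet problem for quadratic polynomials whose Riemannian Hessian vanishes at $x$. Hence $\limsup_{t\to0}\vartheta_t(x)\le\max\Ric_x(\xi,\xi)$.

{\bf (ii) Lower estimate.} Take $\phi$ as above, with $h$ linear. Constants may now depend on the chart and on $K$. Let $\Ric^*$ be equal to $\Ric$ near $x$ and to $Kg$ elsewhere, and put
$$R_t=|\nabla\phi|^{-2}\,\frac1t\int_0^tP_s\big[\Ric^*(\nabla\phi,\nabla\phi)\big]\,ds.$$
We claim that for small $t$ and all bounded Lipschitz functions $f$, near $x$,
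\begin{equation}\label{dirgrad}
\langle\nabla P_tf,\nabla\phi/|\nabla\phi|\rangle\le(1-tR_t+Ct^{3/2})\,(P_t|\nabla f|^2)^{1/2}.
\end{equation}
We prove this at $x$; at nearby points, rescale $\phi$. Assume $P_t|\nabla f|^2(x)=1$ and put $a=\nabla P_tf(x)$, $f_s=P_{t-s}f$. Since $R_t$ is bounded, we may assume $\langle a,\xi\rangle\ge1-Ct$. The quadratic forms
$$Q_s(f)=e^{2|K|s}P_s|\nabla f|^2(x)-|\nabla P_sf|^2(x)$$
are nonnegative by the Bakry-\'Emery estimate \cite{AGS}. It follows that $|a-\xi|^2\le Ct$ and $Q_s(f_s)\le Ct$ for $s\le t$. By (i), also $Q_s(\phi)\le Ct$. Thus $Q_s(f_s-\phi)\le Ct$, and so $P_s|\nabla(f_s-\phi)|^2(x)\le Ct$. Bochner's inequality now gives
$$1-|a|^2\ge2\int_0^tP_s\big[\Ric^*(\nabla f_s,\nabla f_s)\big](x)\,ds\ge2tR_t(x)-Ct^{3/2},$$
which proves \eqref{dirgrad}.

We conclude with Kuwada's argument \cite{Ku}. Let $(\gamma^\tau)_{\tau\in[0,1]}$ be a curve such that $|\partial_\tau P_tf(\gamma^\tau)|\le L(P_t|\nabla f|^2(\gamma^\tau))^{1/2}$ for all $f$. Then $\partial_\tau[P_tf^\tau(\gamma^\tau)]\le L^2/2$ for every Hopf-Lax evolution $f^\tau$. By Kantorovich duality, $W(\hat P_t\delta_{\gamma^0},\hat P_t\delta_{\gamma^1})\le L$. Apply this to short integral curves of $\nabla\phi$ starting at $x$. Since $R_t$ is continuous, we obtain $\vartheta_t(x)\ge R_t(x)-Ct^{1/2}$. At Lebesgue points of $\Ric$ the right hand side tends to $\Ric_x(\xi,\xi)$.
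\end{proof}

\section{Harmonic Charts}

\subsection{The Energy of a Harmonic Map}

For a harmonic map $f=(f^1,\dots,f^k)$ put
$$G_f=\big(\langle\nabla f^a,\nabla f^b\rangle\big)_{ab},\quad J_f=(\det G_f)^{1/2},\quad M_f=\tfrac12\Delta G_f+2|K|G_f\,m,\quad\mu_f=\tr M_f.$$
By Bochner's inequality, $M_f$ is a measure with values in the nonnegative matrices, and
$$|\Hess f|^2m\le\mu_f,\qquad|\Delta G_f|\lesssim\mu_f.$$
Let $G_f(x,r)$ be the mean of $G_f$ over $B=B_r(x)$, and put
$$J_f(x,r)=(\det G_f(x,r))^{1/2},\qquad\theta_f(x,r)=r^{2-n}\tr\big(G_f(x,r)^{-1}M_f(B)\big).$$
We set $\theta_f(x,r)=\infty$ if the mean is singular. The energy $\theta_f$ is invariant under scaling of $d$ and under invertible linear transformations of $f$. It does not increase if components of $f$ are omitted.

We call $f$ \emph{normalized} on $B$ if $G_f(x,r)=I$. In that case the Poincar\'e inequality gives
\begin{equation}\label{poinc}
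\|G_f-I\|_{1,B}\lesssim\theta_f(x,r)^{1/2}.
\end{equation}
If $|\nabla f|\lesssim1$ on $B$, the same holds with exponent $2n/(n-2)$. From now on we fix $p\in(2,2n/(n-2))$. The next lemma improves \eqref{poinc} when the energy grows slowly.

\begin{lemma}\label{lem-osc}
For each $\eta>0$ there are $L,\delta>0$ such that the following holds. Let $|K|L^2\le1$, let $f$ be harmonic near $\overline B_L(x)$ and normalized on $B_1(x)$, and assume
$$\theta_f(x,R)\le\min\{\delta,\,ER^{1/2}\}\qquad\text{for all dyadic }R\in[1,L].$$
Then $\|G_f-I\|^2_{p,B_1(x)}\le\eta E$.
\end{lemma}

\begin{proof}
Let $L$ be dyadic and $\delta$ small in terms of $L$. By \eqref{poinc}, all the means $G_f(x,R)$ lie between $I/2$ and $2I$. In particular, $|\nabla f|\lesssim1$ on $B_1(x)$. Put $\theta=\theta_f(x,L)$, and let $H$ be the harmonic replacement of $G_f$ on $B_L(x)$. Then $\|G_f-H\|_{1,B_L(x)}\lesssim\theta$. By \eqref{poinc} and the gradient estimate, the oscillation of $H$ on $B_1(x)$ is at most $CL^{-1}\theta^{1/2}$. Therefore
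$$\|G_f-I\|_{1,B_1(x)}\lesssim L^{-1}\theta^{1/2}+L^n\theta\le\big(L^{-3/4}+L^{n+1}\delta^{1/2}\big)E^{1/2}.$$
Now interpolate with the bound $CE^{1/2}$ for the exponent $2n/(n-2)$.
\end{proof}

\subsection{Almost Euclidean Spaces}

Until the end of Section \ref{sec-eps} we consider a sequence of non-collapsed RCD$(K_i,n)$-spaces $(X_i,o_i)$ converging to $(\R^n,0)$, with $K_i\to0$. We suppress the index. All assertions are meant for large $i$, and $o(1)$ refers to $i\to\infty$. Balls have bounded radius and lie at bounded distance from $o$, but they may be arbitrarily small. After rescaling such balls to radius one, the spaces still converge to $\R^n$.

A \emph{chart} on a ball is a harmonic map $u$ into $\R^n$ whose energy $\theta_u$ on that ball is $o(1)$. On every ball about $o$ of fixed radius there are charts converging to the identity. The transformation theorem (\cite{CJN}; for RCD-spaces \cite[Section 3]{BNS} and \cite[Section 3]{HP}) reads as follows in this notation:

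\smallskip
\emph{If $u$ is a chart on $2B$, then $\theta_u=o(1)$ uniformly on all balls contained in $B$.}
\smallskip

Let $f$ consist of some of the components of $u$. By \eqref{poinc}, for each fixed $L$,
\begin{equation}\label{neigh}
G_f(z,\rho)=(1+o(1))\,G_f(x,r)\qquad\text{if }d(x,z)\le Lr,\quad r/L\le\rho\le Lr,
\end{equation}
in the sense of quadratic forms. In particular, if $u$ is normalized on one of these balls, then $|\nabla u|\lesssim1$ there.

\begin{lemma}\label{lem-neg}
Let $u$ be a chart on $4B$, normalized on $B$. Then $\fint_BJ_u^{-a}\,dm\le C(n,a)$ for each fixed $a>0$.
\end{lemma}

\begin{proof}
This is the John-Nirenberg argument. For a ball $B'$ of radius $r'$ with $2B'\subset2B$, normalize $u$ on $B'$ and consider the set in $B'$ where the least eigenvalue of $G_u$ is less than $8^{-k}$. Let $a_k$ be the supremum of its relative measure over all $B'$.

For $k\ge1$ and a Lebesgue point $x$ of $G_u$ in this set, let $\rho=2^{-j}r'$, $j\ge0$, be maximal with $|G_u(x,\rho)-I|>1/2$. By \eqref{neigh}, $\rho=o(r')$ and $G_u(x,5\rho)\ge I/8$. Select disjoint balls $B_\rho(x)$ whose fivefold enlargements cover almost all of the set. Their total measure is at most $2\int_{2B'}|G_u-I|\,dm=o(1)\,m(B')$. Hence $a_k\le o(1)\,a_{k-1}$, uniformly in $k$.
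\end{proof}

In the remaining lemmas, $u$ is a chart on a sufficiently large multiple of the ball considered.

\begin{lemma}\label{lem-scales}
Let $f$ consist of components of $u$, with $G_f(x,1)=I+o(1)$. Put $\Sigma_k=\sum_{l=0}^k\theta_f(x,r_l)$. Then, uniformly in $k\ge0$,
$$(1-o(1))\,e^{-C\Sigma_k}I\le G_f(x,r_k)\le(1+o(1))\,I,\qquad J_f(x,r_k)\lesssim e^{-c\Sigma_k}.$$
In particular, $\sum_{k\ge0}J_f(x,r_k)\,\theta_f(x,r_k)\lesssim1$.
\end{lemma}

\begin{proof}
Let $H_k$ be the value at $x$ of the harmonic replacement of $G_f$ on $B_{r_k}(x)$. By \eqref{poinc} and the mean value inequality, $H_k=(1+o(1))G_f(x,r_k)$. Let $\gamma_k$ be the difference of the Green functions of $B_{r_k}(x)$ and $B_{r_{k+1}}(x)$ with pole $x$. Then $0\le\gamma_k\lesssim r_k^{2-n}$, and $\gamma_k\gtrsim r_k^{2-n}$ on $B_{r_{k+1}}(x)$. Moreover,
$$H_k-H_{k+1}=2\int\gamma_k\,dM_f-4|K|\int\gamma_kG_f\,dm.$$
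The first term is nonnegative, and its trace with respect to $H_k$ lies between $c\theta_f(x,r_{k+1})$ and $C\theta_f(x,r_k)$. The second is bounded by $C|K|r_k^2H_k$. Iteration gives the matrix bounds. The bound for $J_f$ follows from the concavity of $\log\det$.
\end{proof}

The volume deficit enters only through the next lemma. It is essential that the estimate is linear in
$$\bar D(x,r):=\fint_{B_r(x)}D_{64r}\,dm.$$

\begin{lemma}\label{lem-sharp}
Let $u$ be normalized on $B=B_r(x)$. There is a harmonic map $u':8B\to\R^n$ with
$$\|\nabla(u-u')\|_{2,8B}=o(1),\qquad\mu_{u'}(8B)\lesssim r^{n-2}\bar D(x,r).$$
Moreover,
\begin{equation}\label{micro}
\mu_u(B)\lesssim r^{n-2}\bar D(x,r)+r^{-n}\Big(\int_{4B}|\Hess u|\,dm\Big)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=1$ and $\bar D=\bar D(x,1)$. Note that $|K|\le\bar D=o(1)$. Choose $x_0,\dots,x_n\in B$, close to the vertices of a fixed nondegenerate simplex, with $D_{64}(x_j)\lesssim\bar D$. Put $q_j=d^2(x_j,\cdot)/2$.

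By Laplace comparison, $\Delta q_j-n\,m\le C|K|\,m$ on $B_{64}(x_j)$. The integral of $\phi=(64^2/2-q_j)_+$ against this measure is $\int_{B_{64}(x_j)}(2q_j-n\phi)\,dm$. This vanishes in $\R^n$. Here it is $O(\bar D)$, because $|m(B_\rho(x_j))-\omega_n\rho^n|\lesssim\bar D$ for $\rho\le64$. Hence $|\Delta q_j-n\,m|(20B)\lesssim\bar D$.

Solve $\Delta f_j=n$ on $20B$ with boundary values $q_j$. The standard estimate for measure data gives $\|f_j-q_j\|_{W^{1,1}(20B)}\lesssim\bar D$, and $|\nabla f_j|\lesssim1$ on $16B$. Since $|\nabla q_j|^2=2q_j$, we get $\||\nabla f_j|^2-2f_j\|_{1,16B}\lesssim\bar D$.

On functions with constant Laplacian,
$$\mathcal B(f)=\tfrac12\Delta|\nabla f|^2+\big(2|K||\nabla f|^2-\tfrac1n(\Delta f)^2\big)m$$
is a nonnegative, measure valued quadratic form. For a cut-off function $\phi$ equal to $1$ on $8B$ and supported in $16B$,
$$\int\phi\,d\mathcal B(f_j)=\frac12\int\big(|\nabla f_j|^2-2f_j\big)\Delta\phi\,dm+O(|K|)\lesssim\bar D.$$
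So the harmonic functions $f_j-f_0$ satisfy $\mu_{f_j-f_0}(8B)=\mathcal B(f_j-f_0)(8B)\lesssim\bar D$. They subconverge to affine functions with uniformly independent gradients. Suitable bounded linear combinations of them give $u'$.

For \eqref{micro}, let $T$ be the mean of $(\langle\nabla u^a,\nabla u'^b\rangle)_{ab}$ over $4B$, and put $w=u-Tu'$. We may assume that $u'$ is normalized on $4B$. Since the tangent module has dimension $n$ and the gradients are bounded,
$$|\nabla w|\lesssim\big|(\langle\nabla u^a,\nabla u'^b\rangle)_{ab}-T\big|+|G_{u'}-I|\qquad\text{on }4B.$$
By the Poincar\'e inequality, $\|\nabla w\|_{1,4B}\lesssim\|\Hess u\|_{1,4B}+\bar D^{1/2}$. As $w$ is harmonic, $\mu_w(B)\lesssim\sup_{2B}|\nabla w|^2\lesssim\|\nabla w\|_{1,4B}^2$. Finally, $\mu_u\le2\mu_w+2\mu_{Tu'}$.
\end{proof}

\subsection{A Gauss-Bonnet Flux}

Lemma \ref{lem-neg} allows us to calculate with moving frames. Consider finitely many Lipschitz functions with bounded Laplacian, including the components of $u$. Call a function \emph{admissible} if it depends smoothly, where $J_u>0$, on the inner products of their gradients, with values and first derivatives bounded by a power of $1/J_u$. By cutting off where $J_u$ is small, we see that it is locally a $W^{1,1}$-limit of bounded $W^{1,2}$-functions. So we may integrate by parts.

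Vector fields $\sum c_a\nabla u^a$ with admissible coefficients are differentiated by the Leibniz rule. Their divergence is the trace of their covariant derivative. Any pointwise identity between gradients and Hessians which holds for all smooth functions on $\R^n$ is algebraic, and hence holds here almost everywhere.

Orient the tangent module by $\nabla u^1,\dots,\nabla u^n$. By the preceding remarks, the cross product of $\nabla f^2,\dots,\nabla f^n$ is divergence free whenever the $f^a$ are Lipschitz with bounded Laplacian. This is Piola's identity. It gives
\begin{equation}\label{piola}
\int\det(\nabla\zeta,\nabla f^2,\dots,\nabla f^n)\,dm=0
\end{equation}
if $\zeta$ is Lipschitz or admissible and one of the $n$ functions has compact support.

Now write $u=(y,v)$, where $y$ has $n-2$ components and $v$ has two. Let $e_1,\dots,e_n$ be obtained from $\nabla u^1,\dots,\nabla u^n$ by the Gram-Schmidt procedure. For compactly supported Lipschitz functions $\psi$ define
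$$\Phi_u(\psi)=-\int\langle V_u,\nabla\psi\rangle\,dm,\qquad V_u=J_y\sum_{\alpha=n-1}^n\big(\nabla_{e_\alpha}e_\alpha-(\dv e_\alpha)e_\alpha\big).$$
On the product of $\R^{n-2}$ with a smooth surface, with $y$ the projection, $\dv V_u$ is twice the Gauss curvature. If $T$ is lower triangular with positive diagonal, then $Tu$ has the same frame as $u$. If this $T$ normalizes $u$ on $B_r(x)$, it follows that
\begin{equation}\label{homog}
\Phi_u=J_y(x,r)\,\Phi_{Tu}.
\end{equation}

\begin{lemma}\label{lem-flux}
Let $\psi$ be supported in $B=B_r(x)$, with $\Lip\psi\le1/r$. If $G_u(x,r)=I+o(1)$, then
\begin{equation}\label{flux0}
\Big|\Phi_u(\psi)-\frac12\int\psi\,d(\Delta\tr G_v)\Big|\lesssim r^{n-2}\theta_u(x,r)^{1/2}\|G_u-I\|_{p,B}.
\end{equation}
Without any normalization,
\begin{align}
|\Phi_u(\psi)|&\lesssim r^{n-2}J_y(x,r)\,\theta_u(x,r),\label{flux1}\\
|\Phi_u(\psi)|&\lesssim r^{n-2}J_y(x,r)\big(\theta_y(x,r)+\bar D(x,r)\big).\label{flux2}
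\end{align}
\end{lemma}

\begin{proof}
By approximation we may assume that $\Delta\psi$ is bounded.

{\bf (i) Linearization.} Put $h=G_u-I$, and let $\lambda$ be the lower triangular matrix with $\lambda+\lambda^T=h$. At a point where $h=0$ we have $\nabla e_\alpha=\Hess u^\alpha-\sum_ad\lambda_{\alpha a}\otimes e_a$. Define the antisymmetric matrix
$$b^{ac}=\sum_{\alpha=n-1}^n(\delta_{c\alpha}\lambda_{\alpha a}-\delta_{a\alpha}\lambda_{\alpha c}).$$
Since $\tr\Hess u^\alpha=0$, we obtain
$$V_u=\frac12\nabla\tr G_v+\sum_{a,c}\langle\nabla b^{ac},\nabla u^a\rangle\nabla u^c+O\big(J_u^{-C}|h||\Hess u|\big).$$
Indeed, $V_u$ and the two explicit terms are linear in $\Hess u$, their coefficients are smooth in $G_u$, and the formula is exact where $h=0$. By antisymmetry of $b$ and symmetry of $\Hess\psi$,
$$\sum_{a,c}\int\langle\nabla b^{ac},\nabla u^a\rangle\langle\nabla u^c,\nabla\psi\rangle\,dm=-\sum_{a,c}\int b^{ac}\Hess u^c(\nabla u^a,\nabla\psi)\,dm.$$
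Now \eqref{flux0} follows from H\"older's inequality and Lemma \ref{lem-neg}. Together with \eqref{homog} and the Sobolev inequality, it gives \eqref{flux1}.

{\bf (ii) Change of frame.} By \eqref{homog} we may assume that $u$ is normalized on $B$. Take $u'=(y',v')$ from Lemma \ref{lem-sharp}, and put $u_\tau=(y,(1-\tau)v+\tau v')$ for $\tau\in[0,1]$. Since $\|G_{u_\tau}-I\|_{1,8B}=o(1)$, these maps are charts on $4B$, uniformly in $\tau$. By Lemma \ref{lem-neg} and Fubini, $\int_0^1J_{u_\tau}^{-2}d\tau<\infty$ at a.e.\ point of $B$. At such a point the polynomial $\tau\mapsto J^2_{u_\tau}$ has no zero in $[0,1]$. So the frame depends smoothly on $\tau$ and keeps its orientation.

Only $e_{n-1}$ and $e_n$ move. They rotate with angular velocity $\zeta=\langle\partial_\tau e_{n-1},e_n\rangle$, which is admissible for $u_\tau$. The Leibniz rule gives
$$\partial_\tau V_{u_\tau}=2J_y\big(\langle\nabla\zeta,e_{n-1}\rangle e_n-\langle\nabla\zeta,e_n\rangle e_{n-1}\big).$$
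Hence $\partial_\tau\langle V_{u_\tau},\nabla\psi\rangle=2\det(\nabla y^1,\dots,\nabla y^{n-2},\nabla\zeta,\nabla\psi)$. This is integrable on $[0,1]\times B$, and its integral vanishes by \eqref{piola}. Thus $\Phi_u(\psi)=\Phi_{(y,v')}(\psi)$. Applying \eqref{flux1} to $(y,v')$ proves \eqref{flux2}.
\end{proof}

\section{The $\epsilon$-Regularity Theorem}\label{sec-eps}

\subsection{Comparison of Large and Small Scales}

Fix charts $u$ on a large ball about $o$ which converge to the identity. Let $B^j=B_{\rho_j}(x_j)$ be finitely many balls with dyadic radii. They will later cover $S$. Let $s\le1$ be dyadic with $s\le\rho_j$ for all $j$. These data may depend on the suppressed index in any way. Put
$$X_0=\overline B_3(o)\setminus\bigcup_jB^j,\qquad\nu=s^{-2}D_{64s}\,1_{X_0}\,m+\sum_j\rho_j^{n-2}\delta_{x_j}.$$
For dyadic $r$, call the pair $(x,r)$ \emph{bad} if $d(x,o)+r>2$, or if $B_r(x)$ meets some $B^j$ with $\rho_j\ge r$. Define
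$$b(x,r)=r^{2-n}\nu(B_r(x))+1_{\{(x,r)\text{ bad}\}},\qquad\Theta(x,r)=\sum_{l\ge0}2^{-l/2}\,b(x,2^lr).$$
If $d(x,z)\le r$, then $b(z,r)\lesssim b(x,2r)+b(x,4r)$. Here a ball $B^j$ with $\rho_j=r$ is accounted for by its atom in $\nu$. Therefore
\begin{equation}\label{doubl}
\Theta(x,2r)\le\sqrt2\,\Theta(x,r),\qquad\Theta(z,r)\lesssim\Theta(x,r)\quad\text{if }d(x,z)\le r.
\end{equation}
The following estimate does not assume any upper curvature bound.

\begin{proposition}\label{prop-main}
For every choice of the data, the quantity
$$A=\sup\big\{\theta_u(x,r)/\Theta(x,r):\ x\in B_2(o),\ r\in[s,1]\text{ dyadic}\big\}$$
stays bounded along the sequence.
\end{proposition}

\begin{proof}
Since $\Theta(x,r)\gtrsim r^{1/2}$, each $A$ is finite. Assume that $A\to\infty$ along a subsequence, and put $E(x,r)=A\,\Theta(x,r)$. Then $\theta_u\le E$ on the balls in the supremum. Call such a ball \emph{small} if $E(x,r)\le1$. Since $\theta_u=o(1)$, any ball with $\theta_u\ge E/2$ is small. We reach a contradiction by proving that $\theta_u(x,r)=o(E(x,r))$ along every sequence of small balls.

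{\bf (i) Normalization.} Given a small ball, rescale it to radius one. Denote the concentric balls by $B_R$ and its value $E(x,r)$ by $E$. Normalize $u$ on $B_1$ by any linear transformation. In the new scale, write $s=r_\ell$ with $\ell\ge0$.

As $\Theta=E/A=o(E)$, for each fixed dyadic $L$ the ball $B_L$ is not bad, and
$$\nu(B_L)\le C_L\,E/A,\qquad|K|=o(E).$$
From now on we consider only those $B^j$ which meet $B_{16}$. They have $\rho_j<16$, and so
$$\sum_j\rho_j^{n-2}\le\nu(B_{32})=o(E).$$
By \eqref{neigh}, \eqref{doubl} and Lemma \ref{lem-osc}, for each fixed $L\ge1$,
\begin{equation}\label{growth}
\mu_u(B_L)\lesssim L^{n-3/2}E,\qquad\|G_u-I\|^2_{p,B_L}=o(E).
\end{equation}
For $0\le k\le\ell$ put $\Omega_k=B_4\setminus\bigcup_{\rho_j\ge r_k}2B^j$. By the definition of $\nu$,
\begin{equation}\label{Dnu}
s^{n-2}\bar D(z,s)\lesssim\nu(B_s(z))\qquad\text{for }z\in\Omega_\ell.
\end{equation}

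{\bf (ii) Summation over scales.} We claim that for $f=y$ and for $f=u$
\begin{equation}\label{carl}
\sum_{k=0}^\ell r_k^{-2}\int_{\Omega_k}J_f(z,r_k)\,\theta_f(z,16r_k)\,E(z,r_k)\,dm(z)\lesssim E.
\end{equation}
For $z\in\Omega_k$, none of the pairs $(z,r_l)$ with $0\le l\le k$ is bad. Thus
\begin{equation}\label{env}
E(z,r_k)\lesssim A\sum_{l=0}^k2^{-(k-l)/2}\,r_l^{2-n}\nu(B_{r_l}(z))+2^{-k/2}E.
\end{equation}
Let $w\in B_5$ and $z\in B_{r_l}(w)$. By \eqref{neigh}, the matrices $G_f(z,r_k)$ and $G_f(w,r_l)$ agree up to a factor $(1+o(1))^{k-l+1}$. So Fubini's theorem for $M_f$ gives
$$r_k^{-2}\int_{B_{r_l}(w)}J_f(z,r_k)\,\theta_f(z,16r_k)\,dm(z)\lesssim2^{(k-l)/4}\,r_l^{n-2}J_f(w,r_l)\,\theta_f(w,32r_l).$$
Hence the sum in \eqref{env} contributes to \eqref{carl} at most
$$CA\int_{B_5}\sum_{l\ge0}J_f(w,r_l)\,\theta_f(w,32r_l)\,d\nu(w)\lesssim A\,\nu(B_5)\lesssim E,$$
by Lemma \ref{lem-scales}. The last term in \eqref{env} is handled by the same inequality with $l=0$.

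{\bf (iii) The Gauss-Bonnet estimate.} We claim that for each fixed $\beta\in(0,1)$
\begin{equation}\label{GB}
\mu_u(B_1)\le C_\beta\,\mu_y(B_4)+(C\beta+o(1))\,E.
\end{equation}
Let $\phi$ be a cut-off function equal to $1$ on $B_1$ and supported in $B_2$. By \eqref{flux0} and \eqref{growth}, $\mu_v(B_1)\le\Phi_u(\phi)+o(E)$. So it suffices to estimate $\Phi_u(\phi)$.

For each $k$ take a partition of unity $(\psi_{k,a})_a$ subordinate to balls $B_{r_k}(z_{k,a})$ of bounded overlap, with $\Lip\psi_{k,a}\lesssim1/r_k$. Put
$$\tilde\theta_k=\sum_a\theta_y(z_{k,a},2r_k)\,\psi_{k,a},\qquad\Sigma_k=\sum_{l=1}^k\tilde\theta_l.$$
Then
$$\theta_y(\cdot,r_k)\lesssim\tilde\theta_k,\qquad\tilde\theta_k+r_k|\nabla\tilde\theta_k|\lesssim\theta_y(\cdot,4r_k),\qquad r_k|\nabla\Sigma_k|\lesssim1.$$
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Define
$$\chi_k=\chi(\beta\Sigma_k),\qquad\zeta_k=1\wedge\min_{\rho_j\ge r_k}\big(d(\cdot,x_j)/\rho_j-8\big)_+.$$
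Both functions are $C/r_k$-Lipschitz, and $\chi_0=\zeta_0=1$. Hence
$$\phi=\phi\chi_\ell\zeta_\ell+\sum_{k=1}^\ell\phi(\chi_{k-1}-\chi_k)\zeta_k+\sum_{k=1}^\ell\phi\chi_{k-1}(\zeta_{k-1}-\zeta_k).$$
We split each term by the partition of unity of its own scale. A ball $B_{r_k}(z_{k,a})$ on which $\phi\zeta_k$ does not vanish identically lies in $\Omega_k$.

For the first term we use \eqref{flux2}. Each ball $B_s(z)$ that contributes contains a point with $\Sigma_\ell<1/\beta$. By Lemma \ref{lem-scales}, $c_\beta I\le G_y(z,s)\le2I$. With \eqref{Dnu}, the total contribution is at most $C_\beta\mu_y(B_4)+C\nu(B_4)$.

For the first sum, note that
$$|\chi_{k-1}-\chi_k|+r_k|\nabla(\chi_{k-1}-\chi_k)|\lesssim\beta\,\theta_y(\cdot,4r_k).$$
By \eqref{flux1}, the piece on the ball about $z=z_{k,a}$ contributes at most
$$C\beta\,r_k^{n-2}J_y(z,r_k)\,\theta_y(z,8r_k)\,E(z,r_k).$$
By \eqref{carl}, these pieces add up to at most $C\beta E$.

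The $k$-th term of the last sum vanishes outside the balls $9B^j$ with $\rho_j=r_k$. By \eqref{flux1}, this sum contributes at most $C\sum_j\rho_j^{n-2}=o(E)$. This proves \eqref{GB}.

{\bf (iv) Curvature of constant direction.} Identify the limit of the rescaled spaces with $\R^n$ in such a way that $u$, minus a constant, converges to the identity. By \eqref{growth}, the measures $M_u/E$ subconverge to a matrix valued measure $M$ on $\R^n$ with $\tr M(B_L)\lesssim L^{n-3/2}$ for $L\ge1$. We claim:
\begin{equation}\label{polar}
\text{if $M=Q\mu$ for a constant matrix $Q$ and a measure $\mu\ge0$, then }\mu_u(B_1)=o(E).
\end{equation}

First we prove the Bianchi identity $\dv(M-\frac12(\tr M)I)=0$. Let $\varphi\in C_c^\infty(\R^n)$ and $h=G_u-I$. Harmonicity gives $\sum_c\int G_u^{ac}\,\partial_c\varphi(u)\,dm=0$, and \eqref{piola} gives $\int J_u\,\partial_a\varphi(u)\,dm=0$. Since $J_u=1+\frac12\tr h+O(|h|^2)$, it follows from \eqref{growth} that
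$$\sum_c\int\big(h-\tfrac12(\tr h)I\big)^{ac}\,\partial_c\varphi(u)\,dm=o(E).$$
Apply this to $\Delta_{\R^n}\varphi$ and use $\Delta(\partial_c\varphi(u))=(\partial_c\Delta_{\R^n}\varphi)(u)+O(|h|)$. Integrating by parts and dividing by $E$ proves the identity.

In \eqref{polar} we may assume $M\ne0$, $Q\ge0$ and $\tr Q=1$. Then $(Q-\frac12I)\nabla\mu=0$. If $Q-\frac12I$ had rank at least $n-1$, then $\mu$ would be invariant under the translations of a hyperplane. This contradicts $\mu(B_L)\lesssim L^{n-3/2}$. So $\frac12$ is a double eigenvalue of $Q$, and all other eigenvalues vanish. Rotate $u$ so that this eigenspace corresponds to $v$. Then $\mu_y(B_4)=o(E)$, and \eqref{GB} with $\beta\to0$ proves \eqref{polar}.

{\bf (v) The direction is almost constant on most scales.} Let $M^0$ be the restriction of $M_u$ to $B_4$. For $\sigma\in(0,1)$ and dyadic $\rho$, consider the defect in Jensen's inequality,
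$$\Pi_\rho=P_{\rho^2}|P_{\sigma\rho^2}M^0|-|P_{(1+\sigma)\rho^2}M^0|\ge0.$$
The function $t\mapsto\int|P_tM^0|\,dm$ is nonincreasing and bounded by $\mu_u(B_4)$. By telescoping,
\begin{equation}\label{jensen}
\sum_\rho\int\Pi_\rho\,dm\le C_\sigma E.
\end{equation}
We claim that for each $\gamma>0$ there is $\sigma$ such that, far enough along the sequence,
\begin{equation}\label{local}
\theta_u(z,\rho)\le\gamma E(z,\rho)+\sigma^{-1}\rho^2\,\Pi_\rho(z)
\end{equation}
whenever $z\in B_2$, $s\le\rho\le\sigma$ and $G_u(z,\rho)\ge I/2$.

Otherwise there are counterexamples along a subsequence, with $\sigma\to0$. The balls $B_\rho(z)$ are small, because $\gamma E(z,\rho)\le\theta_u(z,\rho)=o(1)$. Also $\rho^2\Pi_\rho(z)\le\sigma E(z,\rho)$. Rescale so that $\rho=1$. Let $Q$ be the matrix of norm one in the direction of $P_{1+\sigma}M^0(z)$. Then
$$P_1\big(|P_\sigma M^0|-\langle P_\sigma M^0,Q\rangle\big)(z)\le\sigma E(z,\rho).$$
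By \eqref{doubl} and Lemma \ref{lem-scales}, the measures $M^0/E(z,\rho)$ have uniformly polynomial growth about $z$. By the upper Gaussian bound, $(P_\sigma M^0)\,m/E(z,\rho)$ therefore has the same subsequential limit $M$ as $M_u/E(z,\rho)$. The lower Gaussian bound and lower semicontinuity give $|M|=\langle M,Q\rangle$ for the limiting $Q$. So $M$ has constant direction. This persists when $u$ is normalized on $B_\rho(z)$, since $I/2\le G_u(z,\rho)\le2I$. Now \eqref{polar}, applied to these balls, contradicts $\theta_u(z,\rho)>\gamma E(z,\rho)$.

{\bf (vi) Conclusion.} Fix a small $\tau>0$. We have $\sum_j\mu_u(4B^j)\lesssim\sum_j\rho_j^{n-2}=o(E)$. Divide the rest of $B_1$ into the set $Z_1$ where $\sum_{k=0}^\ell\theta_u(z,r_k)\ge\tau$, and its complement $Z_2$.

For $z\in Z_1$, stop the sum when it first reaches $\tau$. Up to that index, $|G_u(z,r_k)-I|\lesssim\tau$ by Lemma \ref{lem-scales}. So the ball $B_{r_k}(z)$ lies in
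$$\Omega_k'=\{w\in\Omega_k\cap B_2:\ G_u(w,2r_k)\ge I/2\}.$$
Estimate $\theta_u(z,r_k)$ by the mean of $C\theta_u(\cdot,2r_k)$ over this ball, and integrate the stopped sum against $\mu_u$. Since $\mu_u(B_{r_k}(w))\lesssim r_k^{n-2}\theta_u(w,2r_k)$, we obtain
$$\tau\,\mu_u(Z_1)\lesssim\sum_{k=0}^\ell r_k^{-2}\int_{\Omega'_k}\theta_u(w,2r_k)^2\,dm(w).$$
The boundedly many terms with $2r_k>\sigma$ are $o(E)$. In the others we apply \eqref{local} to one factor. The part containing $\gamma$ is bounded by \eqref{carl}, because $J_u(w,r_k)\gtrsim1$ on $\Omega'_k$. The part containing $\Pi$ is $o(E)$ by \eqref{jensen}, because the remaining factor is $o(1)$. Thus
$$\mu_u(Z_1)\le(C\gamma/\tau+o(1))\,E.$$

For $z\in Z_2$ we have $|G_u(z,s)-I|\lesssim\tau$. By \eqref{poinc}, for a suitable $C$ the set $Y=\{|G_u-I|\le C\tau\}$ contains all of $B_{4s}(z)$ except a proportion $o(1)$. Cover $Z_2$ by such balls $B_s(z)$ with bounded overlap of the $B_{4s}(z)$. Then \eqref{micro}, \eqref{Dnu} and Cauchy-Schwarz give
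$$\mu_u(Z_2)\lesssim\int_{Y\cap B_5}|\Hess u|^2\,dm+o(E).$$
On $Y$ we have $|\Hess u|\lesssim|\nabla G_u|$, by the identity
$$2\Hess u^a(\nabla u^b,\nabla u^c)=\langle\nabla G_u^{ab},\nabla u^c\rangle+\langle\nabla G_u^{ac},\nabla u^b\rangle-\langle\nabla G_u^{bc},\nabla u^a\rangle.$$
Test $\Delta h^{ab}$ with a cut-off function times the truncation of $h^{ab}$ at the levels $\pm2C\tau$. By \eqref{growth},
$$\int_{Y\cap B_5}|\nabla G_u|^2\,dm\lesssim\tau\,\mu_u(B_8)+\|h\|_{2,B_8}\|\nabla h\|_{2,B_8}\lesssim(\tau+o(1))\,E.$$
Altogether, $\mu_u(B_1)\le(C\gamma/\tau+C\tau+o(1))E$. Letting $\gamma\to0$ and then $\tau\to0$ gives the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-eps}}

Assume that there are counterexamples with $\epsilon\to0$, and rescale them so that $r=\epsilon^{-1/2}$. Then $\Lambda\to0$ and the spaces converge to $\R^n$. It suffices to show that a ball of fixed radius about $o$ is eventually controlled. By Proposition \ref{prop-main} there is a constant $A$ such that, far enough along the sequence, $\theta_u\le A\Theta$ for \emph{all} choices of the data. Constants may now depend on $A$.

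{\bf (i) Decay of the energy.} Fix one such space. Cover $S\cap\overline B_3(o)$ by finitely many balls $B^j$ with dyadic radii and $\sum\rho_j^{n-2}\le\delta$. Then $X_0$ is compact and disjoint from $S$. For $r'\to0$ along the sequence in $(V_\Lambda)$, take the dyadic $s$ with $64s\le r'<128s$. We get $\limsup\nu(B_\rho(x))\lesssim\min\{\rho^n,1\}+\delta$ for all $x,\rho$. Letting $s\to0$ and then $\delta\to0$ yields
$$\theta_u(x,\rho)\le\min\{C\rho^{1/2},o(1)\}\qquad\text{for }x\in B_1(o),\ \rho\le1.$$

{\bf (ii) The Riemannian metric.} By \eqref{poinc} and Campanato's criterion, $G_u$ is uniformly $C^{1/4}$ on $B_{1/2}(o)$, and $G_u=I+o(1)$ there. A harmonic map into $\R^n$ with Gram matrix close to $I$ is a Gromov-Hausdorff approximation. Applying this on all scales shows that $u$ is $(1+o(1))$-bi-Lipschitz on $B_{1/4}(o)$. This ball is a topological manifold \cite{CC,KM}, so its image is open. Applying the same fact to $G_u(x)^{-1/2}u$ in a fixed space, we see that
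$$|G_u(x)^{-1/2}(u(z)-u(x))|/d(x,z)\to1\qquad\text{as }z\to x,$$
uniformly in $x$. Hence $d$ is locally the distance of the H\"older continuous metric $g=G_u^{-1}$. The measure $m$ is its volume, and $u$ is a harmonic coordinate system.

{\bf (iii) Higher regularity.} Summing \eqref{micro} over small balls and using $(V_\Lambda)$ gives $\mu_u\lesssim(1+|\Hess u|^2)\,m$ outside $S$. Moreover $\mu_u(S\cap B_1(o))=0$, because $\mu_u(B_\rho(x))\lesssim\rho^{n-2}$. So $G_u$ is a H\"older continuous $W^{1,2}$-solution of a diagonal elliptic system
$$\Delta_gG_u=O(1+|\partial G_u|^2).$$
Such solutions satisfy interior $C^{1,\alpha}$-estimates \cite[Chapter VI]{Gia}, and then $W^{2,q}$-estimates for all $q<\infty$. Bochner's formula
$$\tfrac12\Delta G_u^{ab}=\langle\Hess u^a,\Hess u^b\rangle+\Ric(\nabla u^a,\nabla u^b)$$
now bounds $\Ric$. Thus a ball of fixed radius about $o$ is controlled. \qed

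\section{Structure and Stability}

Denote by $\mathcal R(K,\kappa)$ the class of non-collapsed RCD$(K,n)$-spaces which satisfy (ii) of Theorem \ref{thm-struct}. By Propositions \ref{prop-riem} and \ref{prop-vol}, such a space satisfies $(V_\Lambda)$ on $X\setminus S$ for any $\Lambda>C(n)(|K|+|\kappa|)$. So Theorem \ref{thm-eps} applies to all its balls. Put
$$r_x=\sup\big\{r\le(\epsilon/\Lambda)^{1/2}:\ m(B_r(x))\ge(1-\epsilon)\,v_{-|K|}(r)\big\},$$
with $\sup\emptyset=0$. If $r_x>0$, then $B_{\epsilon r_x}(x)$ is controlled. Hence the regular points are those with $r_x>0$. They form an open Riemannian set on which $r_x$ is locally bounded away from $0$. We take $S$ to be its complement.

\subsection{No Singularities in Codimension Two}\label{sec-codim}

We follow the strategy of \cite{CN}. Lemma \ref{lem-osc} supplies the main estimate, and the assumption $\H^{n-2}(S)=0$ lets us choose a fibre which avoids $S$.

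\begin{proposition}\label{prop-codim}
Let $X_i\in\mathcal R(K_i,\kappa_i)$ with $K_i,\kappa_i\to0$ and $m(B_1(o_i))\ge v>0$. If $(X_i,o_i)$ converges to a product $(\R^{n-2}\times Z,o)$, then $o$ is a regular point.
\end{proposition}

\begin{proof}
Choose $\Lambda_i\to0$, and let $o\in\{0\}\times Z$. If $o$ is not regular, then $r_{x_i}\to0$ whenever $x_i\to o$. Take harmonic maps $y=y_i:B_8(o_i)\to\R^{n-2}$ converging to the projection. On $B_4(o_i)$ we have $|\nabla y|\lesssim1$, $G_y\to I$ in $L^1$, and $\mu_y\to0$.

{\bf (i) Choice of a fibre.} Put $\omega=dy^1\wedge\dots\wedge dy^{n-2}$, so that $|\omega|=J_y$. On the regular set, the rough Laplacian of $dy^a$ is $\Ric(\nabla y^a,\cdot)$. Hence $\langle\Delta\omega,\omega\rangle\ge-C(|K_i|+|\Hess y|^2)|\omega|$. By Kato's inequality,
$$\lambda:=\Delta J_y+C(|K_i|+|\Hess y|^2)\,m\ge0.$$
This extends across $S$, since $S$ has capacity zero, $J_y$ is bounded and $|\nabla J_y|\lesssim|\Hess y|$. Testing with a cut-off function shows that $\lambda(B_3(o_i))\to0$.

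Fix a small $\delta>0$. Let $\mathcal A_\delta$ be the set of $x\in B_2(o_i)$ with $\theta_y(x,r)>\delta$ for some dyadic $r\le1$. For such $x$ take the largest $r$. It tends to $0$ as $i\to\infty$, uniformly in $x$. Let $\tilde y$ be a normalization of $y$ on $B_{2r}(x)$. By \eqref{poinc}, $\tilde y$ is $C$-Lipschitz on $B_{10r}(x)$, and $\mu_{\tilde y}(B_r(x))\ge\delta r^{n-2}/2$. By Lemma \ref{lem-osc},
$$\|G_{\tilde y}-I\|_{2,B_{2r}(x)}^2\le\eta\delta,$$
where $\eta\to0$ as $\delta\to0$. Let $\phi$ be a cut-off function equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$. Expanding the determinant, for small $\delta$ and large $i$ we get
$$\int J_{\tilde y}\,\Delta\phi\,dm\ge\int\phi\,d\mu_{\tilde y}-C(\eta\delta+|K_i|)\,r^{n-2}\ge\delta r^{n-2}/4.$$
Since $J_y=J_y(x,2r)J_{\tilde y}$, it follows that
$$\H^{n-2}\big(y(B_{10r}(x))\big)\lesssim J_y(x,2r)\,r^{n-2}\lesssim\delta^{-1}\lambda(B_{2r}(x)).$$
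By Vitali's lemma, $\H^{n-2}(y(\mathcal A_\delta))\to0$. Also $y(S)$ is a null set. So there are $\delta_i\to0$ and $a_i\to0$ such that the fibre $F_i=y^{-1}(a_i)\cap\overline B_1(o_i)$ avoids both $S$ and $\mathcal A_{\delta_i}$.

{\bf (ii) Blow-up along the fibre.} Near a regular point of the limit, the spaces converge in $C^{1,\alpha}$ by Theorem \ref{thm-eps}, and $y_i$ converges in $C^1$ to a submersion. So each regular point of $\{0\}\times Z$ near $o$ is a limit of points of $F_i$. Since regular points are dense in $\{0\}\times Z$, the point $o$ is such a limit too. Thus the supremum of $(1-d(x,o_i))/r_x$ over $F_i$ tends to infinity. It is finite for each $i$, as $F_i$ is compact and avoids $S$. Choose $x_i\in F_i$ at which half of the supremum is attained. For each fixed $R$ and large $i$,
$$r_x\ge r_{x_i}/4\qquad\text{for all }x\in F_i\cap B_{Rr_{x_i}}(x_i).$$

Rescale so that $r_{x_i}=1$. A subsequence converges to an RCD$(0,n)$-space $X'$ with Euclidean volume growth. Since $x_i\notin\mathcal A_{\delta_i}$, the maps $y-a_i$, normalized on $B_1(x_i)$, converge to a harmonic map with Gram matrix $I$. Hence $X'=\R^{n-2}\times Z'$, and this map is the projection \cite{ABS}.

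As before, every point of $\{0\}\times Z'$ is a limit of points of $F_i$. Therefore all balls of radius $1/4$ in $X'$ have volume ratio at least $1-\epsilon$. By Theorem \ref{thm-eps}, the convergence is in $C^{1,\alpha}$ everywhere, and $X'$ is smooth and Ricci flat. So $Z'$ is a complete flat surface with quadratic area growth, that is, $X'=\R^n$. By volume convergence this contradicts $r_{x_i}=1$.
\end{proof}

\begin{proposition}\label{prop-closed}
The class $\mathcal R(K,\kappa)$ is closed under non-collapsed pointed convergence. Its members satisfy the additional assertions of Theorem \ref{thm-struct}.
\end{proposition}

\begin{proof}
Let $X$ be a limit of spaces $X_i$ in the class. By volume convergence and Theorem \ref{thm-eps}, each regular point of $X$ has a neighborhood which is a limit of controlled balls. So the regular set is open and Riemannian, with $\Ric\le\kappa g$. Every tangent cone of $X$ is a limit of rescalings of the $X_i$. If it splits off $\R^{n-2}$, then its vertex is regular by Proposition \ref{prop-codim}, so it is $\R^n$. Hence $\dim_\H S\le n-3$, and $X\in\mathcal R(K,\kappa)$.

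In particular, tangent cones belong to $\mathcal R(0,0)$. Outside a set of dimension $n-4$, every point has a tangent cone $\R^{n-3}\times C(Z)$. Away from $\R^{n-3}$ times the vertex, the tangent cones of this space split off $\R^{n-2}$. So it is smooth and Ricci flat there. Thus $Z$ is a closed connected surface of curvature $1$. At a point of $S$ it must be $\mathbb{RP}^2$.

For \eqref{rH}, call $B_\rho(x)$ $\eta$-symmetric if it is $\eta\rho$-close to a ball about a vertex of a cone $\R^{n-2}\times C(Z)$. We claim that for $\eta\le\eta_0(n,K,\kappa,v)$, every such ball with $x\in B_1(o)$ and $\rho\le1$ has $r_x\ge\sqrt\eta\,\rho$. Otherwise rescale counterexamples with $\eta\to0$ so that $\sqrt\eta\,\rho=1$. They subconverge to a cone splitting off $\R^{n-2}$. This cone is $\R^n$ by Proposition \ref{prop-codim}, which contradicts $r_x<1$.

By the quantitative stratification theorem \cite{ABS}, the set of $x\in B_1(o)$ for which no $B_\rho(x)$ with $r\le\rho\le1$ is $\eta$-symmetric has measure at most $C(n,K,v,\eta)\,r^{3-\eta}$. Since $r_H(x)\ge\min\{1,\epsilon r_x\}$, this proves \eqref{rH}.
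\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{lemma}\label{lem-null}
Assume that $(V_\Lambda)$ holds on an open set $U\subset X$. Then the regular points of $U$ form an open Riemannian set with locally bounded Ricci curvature. Its complement $S$ in $U$ satisfies $\H^{n-2}(S)=0$.
\end{lemma}

\begin{proof}
The first assertion follows from Theorem \ref{thm-eps}. That theorem also shows that $m(B_r(x))<(1-2\epsilon)\omega_nr^n$ for $x\in S$ and small $r$. Let $S'\subset S$ be compact. Then $D_r\ge\epsilon$ on the $c(n)r$-neighborhood of $S'$ for small $r$. Take $\chi\in C_c(U)$ with $\chi\ge0$ and $\chi=1$ near $S'$. Along the sequence in $(V_\Lambda)$, this neighborhood has measure at most $Cr^2(\Lambda\int\chi\,dm+o(1))$. Hence $\H^{n-2}(S')\lesssim\Lambda\int\chi\,dm$. The integral can be made arbitrarily small, since $m(S')=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-struct} and \ref{thm-stab}]
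Assume (i). By Proposition \ref{prop-vol} and Lemma \ref{lem-null}, $X$ is Riemannian outside a closed $\H^{n-2}$-null set. The contraction estimate gives $\vartheta_t\ge(1-e^{-Kt})/t$. So Fatou's lemma and Proposition \ref{prop-riem} yield $\Ric\le\kappa g$.

Assume (ii). By Proposition \ref{prop-riem}, $\lim_{t\to0}\vartheta_t\le\kappa$ and $\vartheta_t\lesssim r_H^{-2}+|K|$ almost everywhere. This bound is locally integrable by \eqref{rH}, and (i) follows by dominated convergence.

The remaining assertions, and Theorem \ref{thm-stab}, now follow from Proposition \ref{prop-closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-einst}]
A $W^{2,q}$-solution of $\Ric=Kg$, $q>n$, is smooth in harmonic coordinates. So the equivalence of (i) and (ii) is Theorem \ref{thm-struct} with $\kappa=K$.

Assume (ii). By elliptic regularity, the full curvature tensor is bounded by $Cr_H(x)^{-2}$ on $B_{cr_H(x)}(x)$. Hence
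$$0\le\frac1{r^2}\Big(1-\frac{m(B_r(x))}{v_K(r)}\Big)\lesssim r_H(x)^{-2}.$$
The middle expression tends to $0$ at regular points. By \eqref{rH} and dominated convergence, (iii) holds, and even with $\lim$ in place of $\liminf$.

Assume (iii). Then $(V_\Lambda)$ holds on each ball with $\Lambda=C|K|$. By Lemma \ref{lem-null}, $X$ is Riemannian outside a closed $\H^{n-2}$-null set. Proposition \ref{prop-riem} and Fatou's lemma give $\scal\le nK$. Since $\Ric\ge Kg$, we get $\Ric=Kg$, and Theorem \ref{thm-struct} gives (i).

Finally, let $X$ be compact. Minimality means that $\liminf_{t\to0}t^{-1}\int(Z_t^K-Z_t)\,dm=0$. It implies (iii) by the inequality in \eqref{gauss}. Conversely, it follows from (iii) with a full limit, by the identity in \eqref{gauss} and dominated convergence.
\end{proof}

\begin{remark}
The blow-down $\R^4/\{\pm1\}$ of the Eguchi-Hanson space is a synthetic Einstein space. So is every non-collapsed limit of complete Einstein manifolds with a fixed constant. So is the cone over any closed connected $(n-1)$-manifold with $\Ric=(n-2)g$, which is RCD$(0,n)$ by \cite{Ke}, whether or not it can be smoothed. In contrast, the product of $\R^{n-2}$ with a cone of angle less than $2\pi$ has no averaged upper Ricci bound.

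The lower volume bound in Theorem \ref{thm-stab} cannot be dropped, for any notion which gives the Bakry-\'Emery bound on weighted manifolds. The flat quotients of $\R^3$ by smaller and smaller screw motions of pitch one collapse to the surface $dr^2+r^2(1+r^2)^{-1}d\varphi^2$ with density $e^{-f}=(1+r^2)^{1/2}$. At its origin, $\Ric+\Hess f=2g$.
\end{remark}

\end{document}
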